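\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Ch}{\CC[[\hbar]]}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Oh}{\mathcal{O}_\hbar}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
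\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\begin{abstract}
We show that a smooth affine complex Poisson variety with torsion canonical class has a semi-formal quantization, in the sense of Kontsevich, if and only if it has a Poisson compactification. No condition is imposed on the singularities or the cohomology of the compactification, and the variety itself may be allowed canonical singularities. When the canonical class is arbitrary, a Poisson compactification still yields a quantization of polynomial growth. The proof carries the Poisson structure to a relative minimal model, quantizes this model together with its boundary using Pridham's theorem on local complete intersection stacks, and bounds the poles of quantized functions using the Noetherian property of the Weyl algebra.
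\end{abstract}

\title{Minimal models and semi-formal Poisson quantizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context}
By Kontsevich's formality theorem~\cite{Kon03} and its algebraic versions~\cite{Kon01,Yek}, the coordinate ring $A$ of a smooth affine Poisson variety $X$ can be deformed to an associative product on $A[[\hbar]]$. The resulting algebra is much larger than the quantizations met in practice, such as enveloping algebras or Sklyanin algebras. The degree of the coefficient of $\hbar^k$ in a product may grow with $k$, so it is not clear that any algebra of polynomial growth lies behind the formal one.

To capture the difference, Kontsevich~\cite{Kon01} introduced \emph{semi-formal} quantizations. These are quantizations exhausted by free $\Ch$-modules of finite rank, subject to a finite generation condition recalled in Definition~\ref{def:sf}. They are Noetherian and have polynomial growth. There is an evident necessary condition for their existence: $X$ must have a \emph{Poisson compactification}, meaning a normal projective compactification to which the Poisson structure extends, tangent to an ample divisor at infinity.

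Kontsevich proved the converse when the compactification is smooth and the groups $H^1$ and $H^2$ of its structure sheaf vanish~\cite[\S\S3--4]{Kon01}. In \cite[\S4.1]{Kon01} he remarked that these criteria appear to be too strong, noted that singularities in codimension four would do no harm, and asked what can be said for singular varieties. This leaves the problem of finding the exact criterion.

The extra hypotheses cannot be arranged by the usual means. The cohomology groups are birational invariants of smooth projective varieties, and Poisson structures often acquire poles on every resolution (see \cite{Fu} and Remark~\ref{rmk:nores}). Nor can one expect to quantize an arbitrary compactification as it stands, since there are singular Poisson schemes with no quantization at all~\cite{Mat}.

\subsection{Results}
We work over $\CC$. Our main result is that the necessary condition is sufficient whenever the canonical class is torsion.

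\begin{theorem}[see Theorem~\ref{thm:sf}]\label{thm:main}
Let $X$ be an affine Poisson variety that is smooth, or more generally has canonical singularities, and suppose that its canonical class is torsion. Then the following are equivalent:
\begin{enumerate}
\item $X$ has a semi-formal quantization.
\item $\cO(X)$ has a filtration by finite-dimensional subspaces $A_i$, with finitely generated Rees algebra, such that $\{A_i,A_j\}\subset A_{i+j}$.
\item $X$ has a Poisson compactification.
\end{enumerate}
\end{theorem}

This settles the existence problem for all Poisson structures on affine spaces, on connected linear algebraic groups and on smooth affine complete intersections. It also settles it for all affine symplectic varieties, smooth or with symplectic singularities~\cite{Bea}.

For an arbitrary canonical class we prove a weaker statement. It gives every part of Kontsevich's definition except the finite generation.

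\begin{theorem}[see Theorem~\ref{thm:growth}]\label{thm:main2}
Let $X$ be an affine Poisson variety with rational singularities that has a Poisson compactification. Then there are a filtration $A_\bullet$ as in Theorem~\ref{thm:main}, an integer $N$, and a quantization $A_\hbar$ of $X$ with a split filtration by free $\Ch$-modules $F_i$ of finite rank, such that
\[
A_{i-N}\subset F_i/\hbar F_i\subset A_i\qquad\text{for all } i\ge N.
\]
In particular, the $\CC((\hbar))$-algebra $A_\hbar[\hbar^{-1}]$ has Gelfand--Kirillov dimension $\dim X$.
\end{theorem}

The plan is to replace the compactification by a model with terminal singularities, quantize the model, and take global sections with poles at infinity. Terminal models were used in this way by Namikawa~\cite{Nam} and Losev~\cite{Los} to deform and quantize symplectic singularities. In our setting the bracket may be degenerate and the singularities at infinity are arbitrary, and there are three steps:
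\begin{itemize}
\item Theorem~\ref{thm:model} lifts the Poisson structure and the boundary to a terminal model. Poles are ruled out by Bogomolov--Sommese vanishing on the fibres of an exceptional divisor, in the spirit of the extension theorems for differential forms~\cite{GKK,GKKP}. For surfaces, compare \cite[\S3]{Fu}.
\item Theorem~\ref{thm:quant} quantizes the model. We apply a theorem of Pridham~\cite{Pri} to an auxiliary stack, and remove the resulting gerbe using classes with constant coefficients. The latter device appears in the symplectic case in work of Nest--Tsygan~\cite{NT} and Bezrukavnikov--Kaledin~\cite{BK}.
\item Proposition~\ref{prop:lift} lifts functions on $X$ at the cost of a bounded increase in pole order, even when the boundary of the model is not ample. This is needed only for Theorem~\ref{thm:main2}.
\end{itemize}

\subsection{Implications and related questions}

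\subsubsection{Quadratic brackets}
Suppose that the coefficients of a Poisson structure on $\bA^m$ have degree at most two. The degree filtration then induces a filtration as in Theorem~\ref{thm:main} on every closed Poisson subvariety, whatever its behaviour at infinity. Hence every such subvariety that is smooth has a quantization of polynomial growth, and every Zariski closed symplectic leaf has a semi-formal one. This includes all closed coadjoint orbits of connected algebraic groups. For regular orbits of semisimple groups, a case singled out in \cite[\S4.1]{Kon01}, see Fioresi--Lled\'o--Varadarajan~\cite{FLV}.

\subsubsection{Quantum function fields}
The algebra $A_\hbar[\hbar^{-1}]$ of Theorem~\ref{thm:main2} is a domain of finite Gelfand--Kirillov dimension, and hence an Ore domain~\cite[Chapter 4]{KL}. It therefore has a skew field of fractions, with no hypothesis on the canonical class.

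\subsubsection{The canonical class}
We do not know whether Theorem~\ref{thm:main} holds without the torsion hypothesis. It is used only to find a compactification with rational singularities, and for this it suffices that a power of the canonical sheaf extend to a line bundle on the given compactification (Proposition~\ref{prop:improve}).

\subsubsection{Choices}
Unlike Kontsevich's construction, ours involves choices, and we make no claim of uniqueness. It also uses the analytic topology, which is why we work over $\CC$.

\section{Filtrations and compactifications}

In this section, we fix the definitions and review the necessary condition for semi-formal quantizability.

\subsection{Conventions}
Varieties are irreducible, and of dimension at least two, since otherwise every Poisson bracket vanishes. For singularities we follow \cite{KM}. Terminal singularities are canonical and occur only in codimension at least three. Canonical singularities are rational, and rational singularities are normal and Cohen--Macaulay. If $f:W\to Y$ is a proper birational morphism and $W$ has rational singularities, then $R^1f_*\cO_W$ vanishes wherever $Y$ has rational singularities.

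\subsection{Filtered quantizations}
A filtration $F_0\subset F_1\subset\cdots$ of an algebra is always exhaustive, with $1\in F_0$ and $F_iF_j\subset F_{i+j}$. Its \defn{Rees algebra} is $\bigoplus_{i\ge0}F_iT^i$, where $T$ is a central variable. Let $X$ be an affine Poisson variety and put $A=\cO(X)$.

\begin{definition}[{\cite[Definition 1]{Kon01}}]\label{def:sf}
A \defn{quantization} of $X$ is a $\Ch$-algebra $A_\hbar$ without $\hbar$-torsion, with an isomorphism $A_\hbar/\hbar A_\hbar\cong A$ under which $\hbar^{-1}[-,-]$ induces the Poisson bracket. A filtration $F_\bullet$ of $A_\hbar$ is \defn{admissible} if each $F_i$ is a free $\Ch$-module of finite rank and a direct summand of $F_{i+1}$. It then induces a filtration $\bar F_i=F_i/\hbar F_i$ of $A$. The quantization is \defn{semi-formal} if it has an admissible filtration for which the Rees algebra of $\bar F_\bullet$ is finitely generated.
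\end{definition}

\begin{definition}
A \defn{Poisson filtration} of $A$ is a filtration by finite-dimensional subspaces $A_i$, with finitely generated Rees algebra, such that $\{A_i,A_j\}\subset A_{i+j}$.
\end{definition}

\begin{lemma}\label{lem:necessary}
If $X$ has a semi-formal quantization, then $A$ has a Poisson filtration.
\end{lemma}
\begin{proof}
Since the filtration splits, $[F_i,F_j]\subset\hbar A_\hbar\cap F_{i+j}=\hbar F_{i+j}$. Hence $\{\bar F_i,\bar F_j\}\subset\bar F_{i+j}$.
\end{proof}

\subsection{Poisson pairs}
A \defn{Poisson pair} $(Y,D)$ is a normal variety $Y$ with a Poisson structure $\pi$ and an effective Cartier divisor $D$, not necessarily reduced, whose ideal is a Poisson ideal.

A rational bivector on a normal variety is \defn{logarithmic} along a prime divisor $E$ if it is a section of $\wedge^2\cT(-\log E)$ at the generic point of $E$. By normality, a rational Poisson structure is regular if and only if it has no pole along any prime divisor. In that case $(Y,D)$ is a Poisson pair if and only if $\pi$ is logarithmic along each component of $D$.

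\subsection{Compactifications}
A \defn{Poisson compactification} of $X$ is a Poisson pair $(Y,D)$ with $Y$ projective, $D$ ample, and $Y\setminus D=X$ as Poisson varieties. Replacing $D$ by a positive multiple gives another one.

\begin{lemma}\label{lem:dictionary}
A normal affine Poisson variety has a Poisson compactification if and only if its coordinate ring has a Poisson filtration.
\end{lemma}
\begin{proof}
Given $(Y,D)$, put
\begin{equation}\label{eq:Ai}
A_i=H^0(Y,\cO_Y(iD)).
\end{equation}
The Rees algebra is finitely generated because $D$ is ample. If $t$ is a local equation of $D$, then $\{t,\cO_Y\}\subset t\cO_Y$. Hence $\{t^{-i}\cO_Y,t^{-j}\cO_Y\}\subset t^{-i-j}\cO_Y$.

Conversely, the Rees algebra of a Poisson filtration is a graded Poisson subalgebra of $A[T^{\pm1}]$, with $T$ a Casimir. By Kaledin's theorem~\cite{Kal}, the same is true of its normalization $R$. Then $Y=\Proj R$ is a normal projective Poisson variety in which $X$ is the locus $T\neq0$. For $m$ sufficiently divisible, $T^m$ defines an ample Cartier divisor, whose ideal is Poisson since $T$ is a Casimir.
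\end{proof}

\section{Birational models of Poisson pairs}

In this section, we improve the singularities of a projective Poisson pair $(Y,D)$ without introducing poles in the Poisson structure.

\subsection{Resolutions}\label{sec:res}
Let $g:Z\to Y$ be the functorial log resolution of $(Y,D_{\mathrm{red}})$ from \cite[Chapter 3]{Kol}. Let $\Sigma$ be the reduced preimage of $D\cup Y_{\mathrm{sing}}$, a divisor with simple normal crossings. We need two properties.

First, $g$ is a composition of blowups with centres over $D\cup Y_{\mathrm{sing}}$. So there is an effective divisor $\Gamma$ supported on $\Sigma$ such that $-\Gamma$ is $g$-ample. It contains every exceptional divisor, because such a divisor is covered by contracted curves. After adding $g^*D$, we may assume that the support of $\Gamma$ is all of $\Sigma$.

Second, $g_*\cT_Z(-\log\Sigma)$ is reflexive~\cite[Corollary 4.7]{GKK}. Hence the Hamiltonian vector field of any local function on $Y$ lifts to a section of $\cT_Z(-\log\Sigma)$.

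\subsection{The canonical model}
By \cite[Theorem 1.2]{BCHM}, the relative canonical model
\[
c:Y^c=\Proj_Y\bigoplus_{m\ge0}g_*\cO_Z(mK_Z)\longrightarrow Y
\]
exists. It has canonical singularities, $K_{Y^c}$ is $c$-ample, and $c$ is an isomorphism over the locus where $Y$ has canonical singularities.

Fix $m$ sufficiently divisible and write $mK_Z\sim M+F$, where $F$ is the divisorial part of the base locus over $Y$. Then $F$ is $g$-exceptional, and the birational map $\varphi:Z\dashrightarrow Y^c$ is defined by $g_*\cO_Z(M)$. Every prime divisor of $Y^c$ is the birational image of a prime divisor of $Z$ that does not occur in $F$.

\begin{proposition}\label{prop:canonical}
The bivector $\pi$ is logarithmic along every prime divisor of $Y^c$ that is $c$-exceptional or lies over $D$. In particular, $(Y^c,c^*D)$ is a Poisson pair.
\end{proposition}

The proof uses the Bogomolov--Sommese vanishing theorem~\cite[Corollary 6.9]{EV} in the following form. If $G$ is a projective manifold, $\Delta\subset G$ has simple normal crossings, and $L$ is a big divisor, then every map $\cO_G(L)\to\Omega^p_G(\log\Delta)$ with $p<\dim G$ is zero.

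\begin{proof}
We may assume $\pi\neq0$. For each component $E$ of $\Sigma$, let $k_E\in\ZZ$ be the pole order along $E$ of $\pi$, viewed as a rational section of $\wedge^2\cT_Z(-\log\Sigma)$. Put $P=\sum k_EE$. Thus $\pi$ is a regular section of $\wedge^2\cT_Z(-\log\Sigma)\otimes\cO_Z(P)$ that vanishes on no component of $\Sigma$. If $E$ is not $g$-exceptional, then $k_E\le0$. Put also $a_E=1+\frac1m\mult_EF\ge1$, so that
\[
K_Z+\Sigma\sim_\QQ\tfrac1mM+\sum a_EE.
\]

Suppose that the statement fails. Then some component $E_0$ not contracted by $\varphi$ has $k_{E_0}\ge1=a_{E_0}$. Hence
\[
\lambda=\max_E\frac{k_E-a_E}{\mult_E\Gamma}\ge0.
\]
Fix a component $E$ attaining the maximum, taking $E=E_0$ if $\lambda=0$. Then $k_E\ge a_E\ge1$, so $E$ is $g$-exceptional. Let $p$ be a general point of $E$, and let $G$ be the connected component through $p$ of the fibre of $E\to g(E)$. By generic smoothness, $G$ is a projective manifold of dimension $e\ge1$, and $\Delta=(\Sigma-E)|_G$ has simple normal crossings.

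\textbf{Step one: a big divisor on $G$.} Put $L=(K_Z+\Sigma-P)|_G$. We have
\[
K_Z+\Sigma-P\sim_\QQ\tfrac1mM-\lambda\Gamma+\Theta,\qquad
\Theta=\lambda\Gamma-\sum_{E'}(k_{E'}-a_{E'})E'.
\]
By the choice of $\lambda$ and $E$, the divisor $\Theta$ is effective and does not contain $E$. So $\Theta|_G$ is effective. The relative base locus of $M$ does not contain $p$, so $M|_G$ has a nonzero section. If $\lambda>0$, then $-\lambda\Gamma|_G$ is ample, and $L$ is big. If $\lambda=0$, then $\varphi$ is a local isomorphism at $p$. The sections of $M|_G$ therefore define a generically finite map on $G$, and again $L$ is big.

\textbf{Step two: the leading term of $\pi$.} Choose functions $y_1,\dots,y_d$ on $Y$ near $g(p)$ that restrict to coordinates on $g(E)$. By generic smoothness applied to the strata of $E$, their differentials define a surjection $\cT_Z(-\log\Sigma)|_G\to\cO_G^{\oplus d}$. Its kernel $\cV$ is an extension
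\begin{equation}\label{eq:V}
0\to\cO_G\to\cV\to\cT_G(-\log\Delta)\to0,
\end{equation}
where $\cO_G$ is generated by the Euler field normal to $E$. Taking determinants gives $(K_Z+\Sigma)|_G\sim K_G+\Delta$.

The restriction $\pi_G$ of $\pi$ is a nonzero section of $(\wedge^2\cT_Z(-\log\Sigma)\otimes\cO_Z(P))|_G$. By \S\ref{sec:res}, the contraction of $\pi$ with $dy_i$ is a regular logarithmic vector field. Since $k_E>0$, it follows that the contraction of $\pi_G$ with each $dy_i$ is zero. Hence $\pi_G$ is a section of $\wedge^2\cV\otimes\cO_G(P)$. By \eqref{eq:V}, for $j=1$ or $j=2$ we obtain a nonzero section of
\[
\wedge^j\cT_G(-\log\Delta)\otimes\cO_G(P)\cong\Omega_G^{e-j}(\log\Delta)\otimes\cO_G(-L).
\]
As $L$ is big, this contradicts Bogomolov--Sommese vanishing.
\end{proof}

\begin{example}
Let $X\subset\bA^3$ be the cylinder $y^2=x^3-x$, with brackets $\{x,y\}=0$, $\{z,x\}=2y$ and $\{z,y\}=3x^2-1$. Its closure in $\mathbb{P}^3$ is a Poisson compactification. It is a cone over an elliptic curve, with a non-rational singularity at infinity. The canonical model blows up the vertex. At a general point the exceptional curve has equation $u=1/z$, and $\pi=-u^2\partial_u\wedge v$ with $v$ a vector field on the elliptic curve.
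\end{example}

\subsection{The terminal model}
For the next step we use \cite[Theorem 1.4]{GKKP}: on a variety with klt singularities, every differential form on the smooth locus extends regularly to any resolution.

\begin{lemma}\label{lem:crepant}
Let $h:W\to V$ be a proper birational morphism of varieties with canonical singularities such that $K_W=h^*K_V$. Then every polyvector field $\zeta$ on the smooth locus of $V$ is regular along every prime divisor of $W$.
\end{lemma}
\begin{proof}
The question is local on $V$, so assume that $\cO_V(rK_V)$ has a generator $\theta$. It also generates $\cO_W(rK_W)$. Adjoining an $r$th root $\eta$ of $\theta$ gives normal finite covers $\tilde V\to V$ and $\tilde W\to W$, \'etale over the smooth loci, and a proper birational morphism $\tilde W\to\tilde V$. The cover $\tilde V$ has canonical singularities~\cite[Proposition 5.20]{KM}. The form $\iota_\zeta\eta$ is regular on the smooth locus of $\tilde V$, and hence along every prime divisor of $\tilde W$. Since the volume form $\eta$ has neither zeros nor poles on $\tilde W$, the result follows.
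\end{proof}

\begin{theorem}\label{thm:model}
For every projective Poisson pair $(Y,D)$, there is a projective birational morphism $f:W\to Y$ such that $W$ has terminal singularities and $(W,f^*D)$ is a Poisson pair.
\end{theorem}
\begin{proof}
By \cite[Corollary 1.4.3]{BCHM}, there is a projective birational morphism $h:W\to Y^c$ with $W$ terminal and $K_W=h^*K_{Y^c}$. Let $t$ be a local equation of $D$. By Proposition~\ref{prop:canonical}, the bivector $\pi$ and the vector field $t^{-1}\{t,-\}$ are regular on the smooth locus of $Y^c$, wherever defined. By Lemma~\ref{lem:crepant}, they have no poles on $W$.
\end{proof}

\begin{remark}\label{rmk:nores}
One cannot ask that $W$ be smooth. If the Poisson structure $\pi$ of the symplectic quotient singularity $\bA^4/\pm1$ lifted to a resolution, then $\pi\wedge\pi$ would be regular there. All discrepancies would then be nonpositive, whereas this singularity is terminal and $\QQ$-factorial.
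\end{remark}

\subsection{Improving a compactification}
The divisor $c^*D$ is usually not ample. Repairing this is the one place where a hypothesis on the canonical class is needed.

\begin{proposition}\label{prop:improve}
Let $(Y,D)$ be a Poisson compactification of a variety $X$ with canonical singularities. Suppose that $\cO_X(mK_X)$ extends to a line bundle on $Y$ for some $m>0$. Then $X$ has a Poisson compactification with canonical singularities.
\end{proposition}
\begin{proof}
The map $c$ is an isomorphism over $X$. Passing to a multiple of $m$, assume that $mK_{Y^c}$ is Cartier, and let $\mathcal N$ be the given extension. The line bundle $\cO(mK_{Y^c})\otimes c^*\mathcal N^{-1}$ is $c$-ample and trivial on $X$. It is therefore represented by a Cartier divisor $H$ supported on $Y^c\setminus X$. For $k\gg0$, the divisor $D'=H+kc^*D$ is ample and effective, with support exactly $Y^c\setminus X$. By Proposition~\ref{prop:canonical}, $\pi$ is regular on $Y^c$ and logarithmic along each component of $D'$. So $(Y^c,D')$ is a Poisson compactification.
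\end{proof}

\section{Quantizations of terminal pairs}

In this section, we quantize the pairs produced by Theorem~\ref{thm:model}. From now on, sheaves and cohomology are taken in the analytic topology.

\subsection{Sheaf quantizations}
A sheaf $\cF$ of $\Ch$-modules is a \defn{deformation} of $\cF/\hbar\cF$ if it has no $\hbar$-torsion and $\cF=\varprojlim\cF/\hbar^k\cF$. Induction on $k$ gives the following two facts.
\begin{enumerate}
\item[(D1)] A map of deformations that is an isomorphism modulo $\hbar$ is an isomorphism.
\item[(D2)] If $H^1(U,\cF/\hbar\cF)=0$, then every section of $\cF/\hbar^k\cF$ over $U$ lifts to $\cF$.
\end{enumerate}
In particular, suppose that $\phi$ is a map to a complex space and that (D2) applies to the preimage of every Stein open set. Then $\phi_*\cF$ is a deformation of $\phi_*(\cF/\hbar\cF)$.

\begin{definition}
A \defn{quantization of a Poisson pair} $(W,D)$ consists of a sheaf of $\Ch$-algebras $\Oh$ and a two-sided ideal $\cI\subset\Oh$, such that:
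\begin{enumerate}
\item $\Oh$ is a deformation of the algebra $\cO_W$, and $\hbar^{-1}[-,-]$ induces the bracket.
\item Locally $\cI=\tau\Oh=\Oh\tau$, where $\tau$ lifts an equation of $D$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:quant}
Every projective Poisson pair $(W,D)$ with $W$ terminal has a quantization.
\end{theorem}

The proof occupies the rest of the section.

\subsection{Algebroids}
The source of noncommutativity is the following theorem. It is stated in this form in the introduction of \cite{Pri}, as a special case of Corollary 2.12 there.

\begin{theorem}[Pridham]\label{thm:pridham}
Every Poisson structure on a complex analytic Deligne--Mumford stack with local complete intersection singularities has a deformation quantization algebroid.
\end{theorem}

Such an algebroid is a $\Ch$-linear stack on the \'etale site, which is locally nonempty and any two of whose objects are locally isomorphic. Its reduction modulo $\hbar$ is identified with the stack of line bundles. If objects $P,Q$ lift line bundles $\bar P,\bar Q$, then $\sHom(P,Q)$ is a deformation of $\sHom(\bar P,\bar Q)$, and the commutator of $\sEnd(P)$ induces the Poisson bracket. By the usual obstruction theory (as in \cite[\S3.1]{Kon01}), on an open substack with $H^1(\cO)=H^2(\cO)=0$ every line bundle has a lift. Any two lifts are related by an isomorphism that reduces to the identity.

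\subsection{An auxiliary stack}
On an affine open set $V\subset W$ where $rK_W$ is trivial, consider the cover $V'=\Spec\bigoplus_{j=0}^{r-1}\cO_V(jK_W)$. It is Gorenstein, terminal, and \'etale over the smooth locus~\cite[\S5.2]{KM}. The quotients $[V'/\mu_r]$ glue to the canonical covering stack
\[
\cW'=\Bigl[\Spec_W\bigoplus_{j\in\ZZ}\cO_W(jK_W)\Big/\mathbb G_m\Bigr].
\]
By normality, $\pi$ lifts to $\cW'$, and the ideal of the pullback of $D$ is Poisson.

\begin{lemma}
The stack $\cW'$ is a local complete intersection outside a closed substack of codimension at least four.
\end{lemma}
\begin{proof}
The locus where $V'$ is not a local complete intersection is closed. It lies in the singular locus, so it has codimension at least three. Suppose it has a component of codimension three. A threefold cut out in $V'$ by general hyperplanes meets this component, and is Gorenstein and terminal. By Reid's theorem it has only hypersurface singularities~\cite[Corollary 5.38]{KM}. Hence $V'$ is a local complete intersection at every point of the threefold, a contradiction.
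\end{proof}

Let $W^\circ\subset W$ be the complement of the image of this substack. Over $W^\circ$, let $\cW$ be the stack obtained from $\cW'$ by taking a square root of $D$, as in \cite{Cad}. If $t$ is a local equation of $D$, then $\cW$ has charts
\[
\{w^2=t\}\subset V'\times\bA^1,
\]
with group $\mu_r\times\mu_2$. These are local complete intersections. On the dense open set $w\ne0$ they are \'etale over $V'$ and inherit its bracket. The bracket is regular everywhere, because
\[
\{w,a\}=\tfrac12\,w\,t^{-1}\{t,a\}\qquad\text{for } a\in\cO_{V'}.
\]
So Theorem~\ref{thm:pridham} gives an algebroid $\mathscr A$ on $\cW$.

Let $\rho:\cW\to W^\circ$ be the projection, and let $\cL\subset\cO_\cW$ be the invertible ideal generated by $w$. Since $\rho_*$ takes invariants under finite groups, coherent sheaves on $\rho^{-1}(V)$ have no higher cohomology when $V$ is Stein. Moreover
\begin{equation}\label{eq:push}
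\rho_*\cO_\cW=\rho_*\cL^{-1}=\cO_{W^\circ},\qquad\rho_*\cL=\cO_{W^\circ}(-D).
\end{equation}

\subsection{Cohomology of the open set}
The space $W$ is Cohen--Macaulay and $W\setminus W^\circ$ has codimension at least four. By Scheja's extension theorem~\cite[Chapter II, \S3]{BS}, for every open $U\subset W$ and every line bundle $\mathcal M$ on $U$ we have
\begin{equation}\label{eq:scheja}
H^q(U,\mathcal M)\cong H^q(U\cap W^\circ,\mathcal M)\qquad\text{for } q\le2.
\end{equation}

\begin{lemma}\label{lem:cover}
There is a Stein open cover $(V_\alpha)$ of $W^\circ$ on which every \v Cech $2$-cocycle with values in $\cO$ is cohomologous to a locally constant cocycle.
\end{lemma}
\begin{proof}
The projective variety $W$ has rational singularities, which are Du Bois~\cite{Kov}. Hence $H^2(W,\CC)\to H^2(W,\cO)$ is surjective. By \eqref{eq:scheja}, the map $H^2(W^\circ,\CC)\to H^2(W^\circ,\cO)$ is a surjection onto a finite-dimensional space. Represent finitely many classes spanning the target by locally constant cocycles on one cover, and refine it to a Stein cover. The latter computes $H^2(W^\circ,\cO)$ by Leray's theorem.
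\end{proof}

\subsection{Local quantizations of the pair}
Over $\rho^{-1}(V_\alpha)$, choose objects $P_\alpha$ and $Q_\alpha$ of $\mathscr A$ lifting $\cO_\cW$ and $\cL$. Then $\cB_\alpha=\rho_*\sEnd(P_\alpha)$ is a deformation of $\cO_{V_\alpha}$ inducing the given bracket. Let $\cI_\alpha\subset\cB_\alpha$ be the ideal generated by the endomorphisms of $P_\alpha$ that factor through $Q_\alpha$. This construction is modelled on the correspondence between stacky curves and hereditary orders~\cite{CI}.

\begin{lemma}
The pair $(\cB_\alpha,\cI_\alpha)$ is a quantization of $(V_\alpha,D)$.
\end{lemma}
\begin{proof}
We drop the index and work locally. Put $\cB'=\rho_*\sEnd(Q)$, which is also a deformation of $\cO_{W^\circ}$. Choose $a:Q\to P$ lifting the inclusion $\cL\to\cO_\cW$, and $b:P\to Q$ lifting multiplication by $t$. By \eqref{eq:push} and (D1),
\[
\rho_*\sHom(Q,P)=\cB a=a\cB',\qquad\rho_*\sHom(P,Q)=\cB'b=b\cB.
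\]
So $\cI$ is generated by $\tau=ab$, which lifts $t$. Finally $\cB\tau=a\cB'b=\tau\cB$.
\end{proof}

On overlaps, choose isomorphisms $p_{\alpha\beta}:P_\beta\to P_\alpha$ reducing to the identity. Conjugation by $p_{\alpha\beta}$ is an isomorphism $\phi_{\alpha\beta}:\cB_\beta\to\cB_\alpha$. It sends $\cI_\beta$ onto $\cI_\alpha$, since $Q_\beta\cong Q_\alpha$ on the overlap. The sections $s_{\alpha\beta\gamma}=p_{\alpha\beta}p_{\beta\gamma}p_{\alpha\gamma}^{-1}$ of $1+\hbar\cB_\alpha$ satisfy
\begin{equation}\label{eq:twisted}
\phi_{\alpha\beta}\phi_{\beta\gamma}=\Ad(s_{\alpha\beta\gamma})\phi_{\alpha\gamma},\qquad
s_{\alpha\beta\gamma}s_{\alpha\gamma\delta}=\phi_{\alpha\beta}(s_{\beta\gamma\delta})s_{\alpha\beta\delta}.
\end{equation}

\subsection{Gluing}
\begin{proof}[Proof of Theorem~\ref{thm:quant}]
We modify the solution $(\phi,s)$ of \eqref{eq:twisted} until $s=1$. Suppose that $s\equiv1+\hbar^ku\pmod{\hbar^{k+1}}$ for some $k\ge1$. The second identity in \eqref{eq:twisted} says that $u$ is a \v Cech cocycle with values in $\cO$. By Lemma~\ref{lem:cover}, we can write $u=z+\delta v$ with $z$ a locally constant cocycle. Lift $v_{\alpha\beta}$ to a section $\tilde v_{\alpha\beta}$ of $\cB_\alpha$, put $q_{\alpha\beta}=1-\hbar^k\tilde v_{\alpha\beta}$, and define
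\[
\phi'_{\alpha\beta}=\Ad(q_{\alpha\beta})\phi_{\alpha\beta},\qquad
s'_{\alpha\beta\gamma}=\exp(-\hbar^kz_{\alpha\beta\gamma})\,q_{\alpha\beta}\,\phi_{\alpha\beta}(q_{\beta\gamma})\,s_{\alpha\beta\gamma}\,q_{\alpha\gamma}^{-1}.
\]
The change by $q$ is a gauge transformation, and the exponential factor is a central multiplicative cocycle fixed by every $\phi_{\alpha\beta}$. So \eqref{eq:twisted} still holds. We now have $s'\equiv1\pmod{\hbar^{k+1}}$ and $\phi'\equiv\phi\pmod{\hbar^k}$.

As $k\to\infty$, the products of the successive $q_{\alpha\beta}$ converge. We obtain isomorphisms satisfying the ordinary cocycle condition. They differ from the original $\phi_{\alpha\beta}$ by inner automorphisms, so they still identify the ideals $\cI_\alpha$. The local pairs therefore glue to a quantization $(\cB,\cI^\circ)$ of $(W^\circ,D)$.

Let $j:W^\circ\to W$ be the inclusion. By \eqref{eq:scheja} and (D2), the sheaves $\Oh=j_*\cB$ and $\cI=j_*\cI^\circ$ are deformations of $\cO_W$ and $\cO_W(-D)$. By (D1), a local section of $\cI$ lifting an equation of $D$ generates $\cI$ on either side. The commutator induces the Poisson bracket, since it does so on the dense open set $W^\circ$.
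\end{proof}

\section{Quantizations of affine varieties}

We now pass to global sections and prove the theorems of the introduction.

\subsection{The filtration by pole order}\label{sec:setup}
Let $(Y,D)$ be a Poisson compactification of $X$, and define $A_i\subset A=\cO(X)$ by \eqref{eq:Ai}. Choose $f:W\to Y$ as in Theorem~\ref{thm:model}, and write $D$ also for $f^*D$. By normality and GAGA, $H^0(W,\cO_W(iD))=A_i$. Choose a quantization $(\Oh,\cI)$ of $(W,D)$.

A local generator $\tau$ of $\cI$ is a normal element and a non-zero-divisor, so it can be inverted. It is unique up to a unit. Hence the sheaves
\[
\Oh(iD)=\tau^{-i}\Oh=\Oh\tau^{-i}\subset\Oh[\tau^{-1}]
\]
are globally defined. They are deformations of $\cO_W(iD)$, and their inclusions and products reduce modulo $\hbar$ to the usual ones. Put
\[
F_i=H^0(W,\Oh(iD)),\qquad A_\hbar=\bigcup_{i\ge0}F_i,
\]
and let $\bar F_i\subset A_i$ be the image of $F_i$ under reduction modulo $\hbar$.

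\begin{lemma}\label{lem:admissible}
If $\bigcup_i\bar F_i=A$, then $A_\hbar$ is a quantization of $X$, and $F_\bullet$ is an admissible filtration inducing $\bar F_\bullet$.
\end{lemma}
\begin{proof}
Since $\Oh(iD)$ is a deformation, $F_i$ is torsion-free and $\hbar$-adically separated, and the kernel of $F_i\to A_i$ is $\hbar F_i$. As $A_i$ is finite-dimensional, $F_i$ is free of finite rank. The map $F_i\to F_{i+1}$ is injective modulo $\hbar$, so it splits. Hence $A_\hbar/\hbar A_\hbar=\bigcup_i\bar F_i$. The assertion about the bracket can be checked on $W\setminus D$, where it holds by the definition of $\Oh$.
\end{proof}

It remains to decide which functions on $X$ lift.

\subsection{Rational singularities at infinity}
\begin{theorem}\label{thm:sf}
Let $(Y,D)$ be a Poisson compactification of $X$, and suppose that one of the following holds:
\begin{enumerate}
\item $Y$ has rational singularities.
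\item $X$ has canonical singularities, and $\cO_X(mK_X)$ extends to a line bundle on $Y$ for some $m>0$.
\end{enumerate}
Then $X$ has a semi-formal quantization.
\end{theorem}
\begin{proof}
Proposition~\ref{prop:improve} reduces the second case to the first. In the first case, replace $D$ by a multiple so that $H^1(Y,\cO_Y(iD))=0$ for all $i\ge1$, and apply the construction of \S\ref{sec:setup}. Since $R^1f_*\cO_W=0$, we have $H^1(W,\cO_W(iD))=0$ for $i\ge1$. By (D2), $\bar F_i=A_i$ for $i\ge1$, and $\bar F_0=A_0=\CC$. Now apply Lemma~\ref{lem:admissible}.
\end{proof}

If $K_X$ is torsion, the second hypothesis holds with the trivial line bundle. Together with Lemmas~\ref{lem:necessary} and~\ref{lem:dictionary}, this proves Theorem~\ref{thm:main}.

\subsection{Arbitrary singularities at infinity}
In general $H^1(W,\cO_W(iD))$ does not vanish for large $i$. An obstruction at a given order in $\hbar$ can be removed by allowing a deeper pole along $D$, but doing so at every order would produce unbounded poles. The next result says that one increase suffices for all orders and all functions.

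\begin{proposition}\label{prop:lift}
In the setting of \S\ref{sec:setup}, suppose that $X$ has rational singularities and that $R=\bigoplus_{i\ge0}A_iT^i$ is generated in degree one. Then there is an integer $N$ such that $A_i\subset\bar F_{i+N}$ for all $i\ge0$.
\end{proposition}

\begin{theorem}\label{thm:growth}
Let $(Y,D)$ be a Poisson compactification of a variety $X$ with rational singularities. After replacing $D$ by a multiple, there are a quantization $A_\hbar$ of $X$, an admissible filtration $F_\bullet$ and an integer $N$ such that $A_{i-N}\subset\bar F_i\subset A_i$ for all $i\ge N$. The Gelfand--Kirillov dimension of $A_\hbar[\hbar^{-1}]$ over $\CC((\hbar))$ is $\dim X$.
\end{theorem}
\begin{proof}
Pass to a multiple of $D$ whose section ring is generated in degree one, and apply Proposition~\ref{prop:lift} and Lemma~\ref{lem:admissible}. The rank of $F_i$ is $O(i^{\dim X})$, which bounds the Gelfand--Kirillov dimension from above. For the lower bound, lift a set of generators of $A$. Monomials in the lifts are linearly independent whenever their reductions are.
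\end{proof}

To prove Proposition~\ref{prop:lift}, we lift all monomials at once, by lifting their exponential generating series. The obstructions then form a module over a Weyl algebra. This is a Fourier-transformed version of the passage from differential complexes to induced $\mathscr D$-modules~\cite{Sai}.

\subsection{Generating series}
Consider the sheaf of graded algebras
\[
\cR=\bigoplus_{i\ge0}\Oh(iD)T^i,\qquad\cR_k=\cR/\hbar^k\cR\quad(k\ge1).
\]
The element $T$ is central. Since $\cR_1=\bigoplus_i\cO_W(iD)T^i$ is commutative, we have $[\cR,\cR]\subset\hbar\cR$.

Let $x_0,\dots,x_m$ be a basis of $A_1T\subset R$, and let $\xi_0,\dots,\xi_m$ be central variables of degree $-1$. Locally on $W$, choose lifts $\tilde x_a\in\Oh(D)T$ of the $x_a$. Put $\ell=\sum_a\xi_a\tilde x_a$ and
\[
\cE_k=\cR_k[\xi]\cdot e^\ell\subset\cR_k[[\xi]].
\]
Let $\mathscr D$ be the Weyl algebra generated by the $\xi_a$ and $\partial_a=\partial/\partial\xi_a$. It acts on $\cR_k[[\xi]]$, commuting with multiplication by $T$ and $\hbar$.

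\begin{lemma}\label{lem:E}
The subsheaf $\cE_k$ does not depend on the lifts $\tilde x_a$, and it is stable under $\mathscr D$. It is graded, with $e^\ell$ in degree zero.
\end{lemma}
\begin{proof}
Let $\ell'$ come from other lifts, so that $\ell'-\ell$ is divisible by $\hbar$. An iterated commutator of $j$ elements of $\{\ell,\ell'\}$ is a polynomial in $\xi$ divisible by $\hbar^{j-1}$. By the Baker--Campbell--Hausdorff formula, $e^{\ell'}e^{-\ell}=e^{\hbar\psi}$ in $\cR_k[[\xi]]$ for some $\psi\in\cR_k[\xi]$ of degree zero. Since $\hbar$ is nilpotent, this is a unit of $\cR_k[\xi]$ of degree zero. So $\cE_k$ and its grading are well defined. For stability, use the identity
\[
\partial_a(e^\ell)=\sum_{j\ge0}\frac{\ad_\ell^j(\tilde x_a)}{(j+1)!}\;e^\ell.
\]
The $j$th term is divisible by $\hbar^j$, so the sum is finite in $\cR_k[[\xi]]$.
\end{proof}

\begin{lemma}\label{lem:finite}
The $\mathscr D$-module $H^1(W,\cE_1)$ is Noetherian, and is annihilated by a power of $T$.
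\end{lemma}
\begin{proof}
Put $C=\bigoplus_{i\ge0}H^1(W,\cO_W(iD))T^i$. Each summand is finite-dimensional. By the Leray spectral sequence and Serre vanishing,
\[
H^1(W,\cO_W(iD))\cong H^0\bigl(Y,R^1f_*\cO_W\otimes\cO_Y(iD)\bigr)\qquad\text{for } i\gg0.
\]
The coherent sheaf $R^1f_*\cO_W$ is supported on $D$, because $X$ has rational singularities. Hence $C$ is a finitely generated $R$-module annihilated by a power of $T$.

Modulo $\hbar$, the series $e^\ell$ is a global section $e^{\xi\cdot x}$ of $\cE_1$. Since $W$ is compact, cohomology commutes with direct sums, and $H^1(W,\cE_1)=C[\xi]\,e^{\xi\cdot x}$. For $\gamma\in C$ we have $\partial_a(\gamma e^{\xi\cdot x})=x_a\gamma e^{\xi\cdot x}$. The $x_a$ generate $R$, so generators of $C$ over $R$ give generators of $H^1(W,\cE_1)$ over the Noetherian ring $\mathscr D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Since $\cR$ has no $\hbar$-torsion, there are exact sequences of sheaves of graded $\mathscr D$-modules
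\[
0\to\cE_1\xrightarrow{\hbar^k}\cE_{k+1}\to\cE_k\to0.
\]
Let $\delta_k:H^0(W,\cE_k)\to H^1(W,\cE_1)$ be the connecting map. It is $\mathscr D$-linear, commutes with $T$ and preserves degrees. A section $\sigma$ of $\cE_k$ lifts to $\cE_{k+1}$ if and only if $\delta_k(\sigma)=0$. Multiplication by $\hbar$ maps the $k$th sequence to the next and is the identity on $\cE_1$. Therefore
\begin{equation}\label{eq:shift}
\delta_{k+1}(\hbar\sigma)=\delta_k(\sigma).
\end{equation}
The images of the $\delta_k$ thus form an increasing chain of $\mathscr D$-submodules. By Lemma~\ref{lem:finite}, there are integers $r,\nu\ge1$ such that $\operatorname{im}\delta_k=\operatorname{im}\delta_r$ for all $k\ge r$, and $T^\nu H^1(W,\cE_1)=0$. Put $N=\nu r$.

For any global section $\sigma$ of $\cE_k$, the section $T^\nu\sigma$ lifts to $\cE_{k+1}$. Applying this $r$ times to $e^{\xi\cdot x}$, we obtain a section $\sigma_{r+1}$ of $\cE_{r+1}$, homogeneous of degree $N$, that reduces to $T^Ne^{\xi\cdot x}$.

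No further powers of $T$ are needed. Suppose that $k>r$ and that $\sigma_k\in H^0(W,\cE_k)$ has degree $N$. Then $\delta_k(\sigma_k)=\delta_r(\sigma')$ for some $\sigma'\in H^0(W,\cE_r)$ of degree $N$. By \eqref{eq:shift}, the section $\sigma_k-\hbar^{k-r}\sigma'$ is killed by $\delta_k$. So it lifts to a section $\sigma_{k+1}$ of degree $N$, and
\[
\sigma_{k+1}\equiv\sigma_k\pmod{\hbar^{k-r}}.
\]
The $\sigma_k$ therefore converge to an element of $\varprojlim_kH^0(W,\cE_k)$ of degree $N$ that reduces to $T^Ne^{\xi\cdot x}$.

Let $J$ be a multi-index with $|J|=i$. The coefficient of $\xi^J$ in this limit, viewed as a power series, belongs to
\[
\varprojlim_kH^0\bigl(W,\Oh(iD+ND)/\hbar^k\bigr)\,T^{i+N}=F_{i+N}T^{i+N}.
\]
Its reduction modulo $\hbar$ is $T^Nx^J/J!$. The monomials $x^J$ with $|J|=i$ span $A_iT^i$, so $A_i\subset\bar F_{i+N}$.
\end{proof}

\begin{thebibliography}{GKKP11}

\bibitem[BS76]{BS} C.~B\u{a}nic\u{a} and O.~St\u{a}n\u{a}\c{s}il\u{a}, \emph{Algebraic methods in the global theory of complex spaces}, Wiley, 1976.

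\bibitem[Bea00]{Bea} A.~Beauville, \emph{Symplectic singularities}, Invent. Math. \textbf{139} (2000), 541--549.

\bibitem[BK04]{BK} R.~Bezrukavnikov and D.~Kaledin, \emph{Fedosov quantization in algebraic context}, Mosc. Math. J. \textbf{4} (2004), 559--592.

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[Cad07]{Cad} C.~Cadman, \emph{Using stacks to impose tangency conditions on curves}, Amer. J. Math. \textbf{129} (2007), 405--427.

\bibitem[CI04]{CI} D.~Chan and C.~Ingalls, \emph{Non-commutative coordinate rings and stacks}, Proc. London Math. Soc. \textbf{88} (2004), 63--88.

\bibitem[EV92]{EV} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem[FLV04]{FLV} R.~Fioresi, M.~A.~Lled\'o and V.~S.~Varadarajan, \emph{On the deformation quantization of affine algebraic varieties}, arXiv:math/0406196.

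\bibitem[Fu05]{Fu} B.~Fu, \emph{Poisson resolutions}, J. Reine Angew. Math. \textbf{587} (2005), 17--26.

\bibitem[GKK10]{GKK} D.~Greb, S.~Kebekus and S.~Kov\'acs, \emph{Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties}, Compos. Math. \textbf{146} (2010), 193--219.

\bibitem[GKKP11]{GKKP} D.~Greb, S.~Kebekus, S.~Kov\'acs and T.~Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES \textbf{114} (2011), 87--169.

\bibitem[Kal09]{Kal} D.~Kaledin, \emph{Normalization of a Poisson algebra is Poisson}, Proc. Steklov Inst. Math. \textbf{264} (2009), 70--73.

\bibitem[Kol07]{Kol} J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Princeton Univ. Press, 2007.

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Kon01]{Kon01} M.~Kontsevich, \emph{Deformation quantization of algebraic varieties}, Lett. Math. Phys. \textbf{56} (2001), 271--294.

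\bibitem[Kon03]{Kon03} M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. \textbf{66} (2003), 157--216.

\bibitem[Kov99]{Kov} S.~Kov\'acs, \emph{Rational, log canonical, Du Bois singularities: on the conjectures of Koll\'ar and Steenbrink}, Compositio Math. \textbf{118} (1999), 123--133.

\bibitem[KL00]{KL} G.~Krause and T.~Lenagan, \emph{Growth of algebras and Gelfand--Kirillov dimension}, revised ed., Amer. Math. Soc., 2000.

\bibitem[Los22]{Los} I.~Losev, \emph{Deformations of symplectic singularities and orbit method for semisimple Lie algebras}, Selecta Math. \textbf{28} (2022), Paper No.~30.

\bibitem[Mat97]{Mat} O.~Mathieu, \emph{Homologies associated with Poisson structures}, in: Deformation theory and symplectic geometry (Ascona, 1996), Kluwer, 1997, 177--199.

\bibitem[Nam11]{Nam} Y.~Namikawa, \emph{Poisson deformations of affine symplectic varieties}, Duke Math. J. \textbf{156} (2011), 51--85.

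\bibitem[NT01]{NT} R.~Nest and B.~Tsygan, \emph{Deformations of symplectic Lie algebroids, deformations of holomorphic symplectic structures, and index theorems}, Asian J. Math. \textbf{5} (2001), 599--635.

\bibitem[Pri17]{Pri} J.~P.~Pridham, \emph{Quantisation of derived Poisson structures}, arXiv:1708.00496.

\bibitem[Sai89]{Sai} M.~Saito, \emph{Induced $\mathscr D$-modules and differential complexes}, Bull. Soc. Math. France \textbf{117} (1989), 361--387.

\bibitem[Yek05]{Yek} A.~Yekutieli, \emph{Deformation quantization in algebraic geometry}, Adv. Math. \textbf{198} (2005), 383--432.

\end{thebibliography}
\end{document}
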